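# Subelliptic domains are pseudoconvex up to codimension two, but need not be elliptic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge2$, we prove that a domain in $\mathbb C^n$ with compact complement is subelliptic if and only if the complement is finite. On $\mathbb C^n\setminus\overline{\mathbb B^n}$, every spray is constant on fibres. More generally, every weakly subelliptic domain in a complex manifold arises from a locally Stein domain by removing an analytic set of codimension two and then an analytic set of higher codimension. It follows that weakly subelliptic domains in Stein manifolds carry complete Kähler metrics. The two removals cannot be combined into one, and the example showing this is subelliptic but not elliptic.

## 1. Introduction

A *spray* on a complex manifold $X$ is a holomorphic map $s:E\to X$, defined on a holomorphic vector bundle over $X$, with $s(0_x)=x$. A family of sprays *dominates at* $x$ if the spaces $ds_{0_x}(E_x)$ span $T_xX$. The manifold is *elliptic* if one spray dominates everywhere [G], *subelliptic* if a finite family does [F02], and *weakly subelliptic* if the family of all sprays does. Each property implies the next, and the last implies that $X$ is Oka.

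### Previously known results

Andrist and Wold [AW] proved that $\mathbb C^n\setminus\overline{\mathbb B^n}$ is not subelliptic for $n\geq3$. The strongest later results known to me are the following.

* Let $K$ be compact in a Stein manifold $Y$ of dimension at least $3$. Andrist, Shcherbina and Wold [ASW, Theorem 1.1] proved that $K$ has only finitely many accumulation points if $Y\setminus K$ is elliptic. They also proved that $K$ is empty if $Y\setminus K$ is subelliptic and smoothly bounded.
* For $n\ge3$, Kusakabe [K20] found countable compact sets in $\mathbb C^n$ whose complements are Oka but not weakly subelliptic. He later proved that $\mathbb C^n\setminus K$ is Oka for every compact polynomially convex $K$ and $n\ge2$ [K24]. This complement is not subelliptic if $n\ge3$ and $K$ has infinitely many accumulation points [F23, Corollary 4.4].
* Kusakabe [K26] recently proved that elliptic domains are "meromorphically pseudoconvex". In particular, the part of the hull of a Hartogs figure omitted by such a domain lies locally in a hypersurface. He deduced that $\mathbb C^n\setminus K$ is not *elliptic* when $n\geq2$ and $K=\overline{\operatorname{int}K}\ne\emptyset$ is compact with connected complement. These results concern a single dominating spray.

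### New results

Throughout, $Y$ is a connected complex manifold of dimension $n\ge2$, and domains are connected.

**Theorem A.** *Let $Y$ be Stein and let $K\subset Y$ be compact with connected complement.*

*(a) If $Y\setminus K$ is weakly subelliptic, then $K$ is finite. For $Y=\mathbb C^n$, ellipticity, subellipticity and weak subellipticity of $Y\setminus K$ are each equivalent to finiteness of $K$.*

*(b) Suppose that $Y=\mathbb C^n$ and that $K$ is not contained in a countable union of locally closed complex hypersurfaces. Then every spray on $Y\setminus K$ is constant on fibres.*

In particular, $\mathbb C^2\setminus\overline{\mathbb B^2}$ is not weakly subelliptic. This answers the subellipticity questions in [AW] and [F23, Problem 4.6]. Part (a) also excludes infinite sets with finitely many accumulation points, which [ASW] leaves open even for ellipticity.

Part (a) follows from a general structure theorem.

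**Theorem B.** *Let $\Omega\subset Y$ be a weakly subelliptic domain. Then*
$$\Omega=(\Omega_1\setminus A_2)\setminus A_3,$$
*where $\Omega_1\subset Y$ is a locally Stein domain, $A_2$ is an analytic subset of $\Omega_1$ of pure codimension $2$, and $A_3$ is an analytic subset of $\Omega_1\setminus A_2$ of codimension at least $3$. Either analytic set may be empty.*

**Corollary C.** *Every weakly subelliptic domain in a Stein manifold admits a complete Kähler metric.*

This answers [K26, Problem 1.4], which was posed for elliptic domains.

The set $A_2\cup A_3$ need not be analytic, as the next theorem shows.

**Theorem D.** *Let $p_j=(1/j,e^{-j},e^{-j^2})$ and*
$$X=\big((\mathbb C^2\setminus\{0\})\times\mathbb C\big)\setminus\{p_j:j\ge1\}.$$
*For every $n\ge3$, the domain $X\times\mathbb C^{n-3}$ is subelliptic, but no single spray on it dominates at any point. In particular, it is not elliptic.*

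Whether subellipticity implies ellipticity is a question going back to Forstnerič [F02, F03]. The implication holds for Stein manifolds [F02], for projective manifolds [FL], for weakly pseudoconvex manifolds with a positive line bundle [KM], and in the algebraic category [KZ]. To my knowledge, Theorem D is the first counterexample.

### Method

Vector bundles need not extend across Hartogs figures, so we continue the Taylor coefficients of sprays instead. Kusakabe [K26], following the use of Taylor coefficients in [KM], selects finitely many restrictions of a dominating spray by conditions on these coefficients and then takes symmetric functions. Proposition 3.1 uses the same device. It requires no domination, and it also gives control at generic points of a *prescribed* hypersurface. That control comes from an argument modelled on Néron desingularization. The last step of Theorem B uses Siu's sheaf extension theory, as do [AW, ASW].

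## 2. Preliminaries

We write $\mathcal O$ and $\mathcal M$ for holomorphic and meromorphic functions, and $\Delta$ for the unit disc. Unless stated otherwise, analytic sets and hypersurfaces are closed. The constant $C$ may change from line to line.

### Small sets

Call a subset of an $n$-dimensional complex manifold *$k$-small* if it lies in a countable union of locally closed complex submanifolds of codimension at least $k$. For $k>n$ this means that it is empty. Smallness is a local property.

For a closed set $F$, let $F^{(k)}\subset F$ be the closed set of points near which $F$ is not $k$-small. We use four facts.

* **(S1)** The set $F\setminus F^{(k)}$ is $k$-small. Hence $F^{(k)}$ is empty if it is $k$-small.
* **(S2)** A closed $2$-small set has zero $(2n-3)$-dimensional Hausdorff measure. It therefore disconnects no domain, and holomorphic functions and hypersurfaces extend across it [Sh].
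* **(S3)** A nonempty closed $k$-small set has a nonempty relatively open subset lying in one submanifold of codimension at least $k$. This follows from Baire's theorem.
* **(S4)** If $(\Delta\setminus\{0\})\times S$ is $k$-small in $\mathbb C^n$, then $S$ is $k$-small in $\mathbb C^{n-1}$. To see this, slice the covering submanifolds at a common regular value of the first coordinate.

### Hartogs pairs

A *Hartogs figure* is a set
$$H=\{z\in\Delta^n:\ |z_1|>a\ \text{ or }\ \max_{j\ge2}|z_j|<b\},\qquad 0<a,b<1.$$
An open set $W\subset\mathbb C^n$ is pseudoconvex if and only if $\phi(\overline H)\subset W$ implies $\phi(\Delta^n)\subset W$, for every $H$ and every holomorphic embedding $\phi$ of a neighbourhood of $\overline{\Delta^n}$ into $\mathbb C^n$ [FG, Chapter II].

A *Hartogs pair* $(U,P)$ consists of a polydisc $P$, or $P=\mathbb C^n$, and a domain $U\subset P$ such that every holomorphic function on $U$ extends to $P$. Every meromorphic function on a domain in $\mathbb C^n$ is a quotient of holomorphic functions [KS], so $\mathcal M(U)=\mathcal M(P)$. Every nonempty hypersurface in $P$ has a global reduced equation $\gamma$. It meets $U$, since otherwise $1/\gamma$ would extend holomorphically to $P$.

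**Lemma 2.1.** *Let $(U,P)$ be a Hartogs pair, let $\mu_i\in\mathcal M(P)$, and let $l_i\geq1$ be integers. Call $x\in P$ tame if there are a ball $B\ni x$ and $h_B\in\mathcal O(B)\setminus\{0\}$ such that all $h_B^{l_i}\mu_i$ are holomorphic and bounded by $1$ on $B$.*

*If all points of $U$ are tame, there is $h\in\mathcal O(P)\setminus\{0\}$ such that all $h^{l_i}\mu_i$ are holomorphic and $\sup_i|h^{l_i}\mu_i|^{1/l_i}$ is locally bounded on $P$. If all $\mu_i$ are holomorphic, one can take $h=1$.*

*Proof.* Let $W$ be the open set of tame points. For an irreducible hypersurface $\Gamma\subset P$, put
$$\theta_\Gamma=\sup_i\ (\text{pole order of $\mu_i$ along }\Gamma)/l_i .$$
Comparison with the divisors of the functions $h_B$ gives:

(a) The hypersurfaces with $\theta_\Gamma>0$ form a locally finite family in $W$, and $\theta_\Gamma<\infty$ if $\Gamma$ meets $W$.

We also have:

(b) If $h\in\mathcal O(P)$ and all $h^{l_i}\mu_i$ are holomorphic on an open set $W'\subset W$, then $\sup_i|h^{l_i}\mu_i|^{1/l_i}$ is locally bounded on $W'$.

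Indeed, the supremum is at most $|h/h_B|$ where $h_B\ne0$. Near a zero of $h_B$, apply the maximum principle on small parallel discs whose boundaries lie in a compact subset of $\{h_B\neq0\}$.

Suppose $\phi(\overline H)\subset W$. Then $\phi(\Delta^n)\subset P$. By (a), some nonzero $h\in\mathcal O(P)$ makes all $h^{l_i}\mu_i$ holomorphic on a fixed neighbourhood of $\phi(\overline H)$. By (b), they are bounded by $C^{l_i}$ on $\phi(H)$. By Hartogs' theorem, they are holomorphic with the same bounds on $\phi(\Delta^n)$. Thus $\phi(\Delta^n)\subset W$, and $W$ is pseudoconvex.

The component of $W$ containing $U$ is a domain of holomorphy whose holomorphic functions all extend to $P$. Hence $W=P$. By (a) we can choose a nonzero $h\in\mathcal O(P)$ vanishing to order at least $\theta_\Gamma$ along each $\Gamma$. Now apply (b). ∎

## 3. Continuation of fibre polynomials

Let $(U,P)$ be a Hartogs pair and $E\to U$ a holomorphic vector bundle of rank $r$, with a hermitian norm. A sequence $(a_\nu)_{\nu\ge0}$ of holomorphic functions on $E$ is *admissible* if each $a_\nu$ is a homogeneous polynomial of degree $k_\nu\ge1$ on fibres and
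$$|a_\nu(v)|\le(C\|v\|)^{k_\nu},$$
with $C$ independent of $\nu$ and locally uniform on $U$.

**Proposition 3.1.** *Let $(a_\nu)$ be admissible. Let $\Gamma\subset P$ be an irreducible hypersurface such that $a_0\not\equiv0$ on $E|_{\Gamma\cap U}$. There are a hypersurface $D\supset\Gamma$ in $P$, a proper analytic subset $T\subset U$, and an integer $e\geq1$ with the following property. Consider either of these situations.*

* *(I) $p\in P\setminus D$, the set $V$ is a sufficiently small polydisc around $p$, and $\rho:V\to P\setminus D$ is the inclusion.*
* *(II) $p\in\Gamma\setminus\operatorname{Sing}D$, the set $V$ is a sufficiently small polydisc around $0\in\mathbb C\times\mathbb C^{n-1}$, and $\rho(\zeta,y')=(\zeta^e,y')$ in coordinates $(u_1,u')$ centred at $p$ in which $D=\{u_1=0\}$.*

*Then there are $\hat a_\nu\in\mathcal O(V)$ such that:*

1. *$|\hat a_\nu|\le C^{k_\nu}$ for all $\nu$, and $\hat a_0$ has no zeros;*
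2. *whenever $\rho(y)\in U\setminus(D\cup T)$, there is $v\in E_{\rho(y)}$ with $a_\nu(v)=\hat a_\nu(y)$ for all $\nu$.*

If only (I) is needed, it suffices that $a_0\not\equiv0$, since a suitable hyperplane section then serves as $\Gamma$.

*Proof.* **Step 1: the field generated by the $a_\nu$.** Put $\mathbb K=\mathcal M(P)=\mathcal M(U)$. Let $R\subset\mathcal M(E)$ be the $\mathbb K$-algebra generated by the $a_\nu$, and let $L$ be its fraction field. Cover $U$ by countably many balls $B$ over which $E$ is trivial, and put $\mathbb K_B=\mathcal M(B)$. In fibre coordinates, $R\subset\mathbb K_B[v_1,\dots,v_r]$.

The fields $L$ and $\mathbb K_B$ are linearly disjoint over $\mathbb K$. Indeed, finitely many elements of $R$ are meromorphic sections of one bundle $\bigoplus_{k\le k'}\operatorname{Sym}^kE^*$ on $U$. Suppose they form a minimal $\mathbb K_B$-linearly dependent set. Their wedge product vanishes on $B$, hence on $U$. Cramer's rule then expresses one of them in terms of the others with coefficients in $\mathcal M(U)=\mathbb K$.

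It follows that $d=\operatorname{trdeg}_{\mathbb K}L\le r$. Also $d\ge1$, since $a_0$ is nonconstant on some fibre. By the Jacobian criterion, $f=(f_1,\dots,f_d)\in R^d$ is a transcendence basis if and only if
$$\omega_f:=d_vf_1\wedge\dots\wedge d_vf_d\not\equiv0,$$
where $d_v$ is the differential along fibres.

For such an $f$, the fields $L$ and $\mathbb K_B(f)$ are linearly disjoint over $\mathbb K(f)$. The algebraic closure of $\mathbb K_B(f)$ in the finitely generated extension $\mathbb K_B(v)$ has finite degree. Hence $[L:\mathbb K(f)]<\infty$.

**Step 2: a basis adapted to $\Gamma$.** Choose an irreducible component $\Gamma_0$ of $\Gamma\cap U$ over which $a_0\not\equiv0$. Let $\operatorname{ord}$ denote the order along $E|_{\Gamma_0}$. On $\mathbb K$ this is the order along $\Gamma$. Let $\gamma$ be a reduced equation of $\Gamma$.

Consider transcendence bases $f\in R^d$ with all $\operatorname{ord}f_i\geq0$. Such bases exist among the $a_\nu$. Choose one minimizing the nonnegative integer $\operatorname{ord}\omega_f$. We claim that, for every $\Phi\in\mathbb K[X_1,\dots,X_d]$,
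$$\operatorname{ord}\Phi(f)=\text{the least order of a coefficient of }\Phi. \tag{3.1}$$

Suppose not. Then some $\Phi$ has coefficients of nonnegative order, has nonzero reduction $\overline\Phi$ modulo $\gamma$, and satisfies $\operatorname{ord}\Phi(f)>0$. Choose it with $\deg\overline\Phi$ minimal. The reduction is nonconstant, so $\partial_i\overline\Phi\ne0$ for some $i$. Minimality gives $\operatorname{ord}(\partial_i\Phi)(f)=0$.

Replace $f_i$ by $\Phi(f)/\gamma$, which lies in $R$ and has nonnegative order. This multiplies $\omega_f$ by $(\partial_i\Phi)(f)/\gamma$. We obtain a transcendence basis with smaller $\operatorname{ord}\omega_f$, a contradiction. This proves (3.1).

**Step 3: specialization.** Choose a finite $\mathbb C$-linear combination $g$ of the $a_\nu$ with $L=\mathbb K(f)(g)$. Let $Q\in\mathbb K(f)[\Lambda]$ be its monic minimal polynomial, of degree $m$. Choose $q\in\mathcal O(P)\setminus\{0\}$ such that all $qf_i$ are holomorphic on $E$.

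For each ball $B$, order the fibre coordinates so that $J=\det(\partial f_i/\partial v_j)_{i,j\le d}\neq0$, and put $v''=(v_{d+1},\dots,v_r)$. Then $\mathcal A_B=\mathcal O(B)[f,v'']$ is a polynomial ring over $\mathcal O(B)$, and $\mathbb K_B(v)$ is algebraic over its fraction field. By Step 1, $Q$ remains irreducible over that fraction field. Choose $\beta_B\in\mathcal A_B\setminus\{0\}$ such that $\beta_BQ\in\mathcal A_B[\Lambda]$ and
$$\beta_Bv_1,\ \dots,\ \beta_Bv_r,\ \ \beta_B/J,\ \ \beta_B/q\quad\text{are integral over }\mathcal A_B. \tag{3.2}$$

Let $\mathbb F\subset\mathbb K(f)$ be a countable subfield containing the coefficients of $Q$ and the coordinates of all $a_\nu$ in the basis $1,g,\dots,g^{m-1}$. The field $L_0=\mathbb F(g)\cong\mathbb F[\Lambda]/(Q)$ contains all $a_\nu$.

Write each nonzero $\varphi\in\mathbb F$ as $\Phi(f)/\Psi(f)$ with $\Phi,\Psi\in\mathbb K[X]$. By (3.1), a point $c\in\mathbb C^d$ outside countably many proper algebraic sets satisfies
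$$\operatorname{ord}\Phi(c)=\operatorname{ord}\Phi(f),\qquad \operatorname{ord}\Psi(c)=\operatorname{ord}\Psi(f)$$
for all these polynomials. We may also require that, for each $B$, there is $c''\in\mathbb C^{r-d}$ with
$$h_B:=\beta_B(\,\cdot\,,c,c'')\in\mathcal O(B)\setminus\{0\}.$$
Fix such a $c$. Then $\varphi\mapsto\varphi^c=\Phi(c)/\Psi(c)$ is a field embedding $\mathbb F\to\mathbb K$ that **preserves orders**.

In particular, $Q^c$ has nonzero discriminant. Let $D_0\subset P$ be a hypersurface containing $\Gamma$, the zeros of $q$, the poles of the coefficients of $Q^c$, and the zeros of its discriminant. Locally on $P\setminus D_0$, the polynomial $Q^c$ has $m$ holomorphic roots with distinct values. Each root $\lambda$ defines an embedding $\iota_\lambda$ of $L_0$ into the local meromorphic functions, given by $\varphi\mapsto\varphi^c$ and $g\mapsto\lambda$.

**Step 4: realizing the roots in $E$.** Say that a root $\lambda$ is *realized* at $x\in U\setminus D_0$ if some $v\in E_x$ satisfies
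$$f(v)=c,\qquad g(v)=\lambda(x),\qquad\omega_f(v)\ne0.$$
In that case, the implicit function theorem extends $v$ to a local holomorphic section on which $f=c$. Substitute this section into $Q(g)=0$, after clearing denominators. Since the roots are distinct, $g=\lambda$ on the section. Substituting it into the expressions for the $a_\nu$ in powers of $g$ then shows that each $\iota_\lambda a_\nu$ is holomorphic at $x$, with
$$(\iota_\lambda a_\nu)(x)=a_\nu(v)\quad\text{for all }\nu. \tag{3.3}$$

We claim that if $x\in B\setminus D_0$ and $h_B(x)\ne0$, then every root is realized at $x$ by a vector satisfying
$$\|v\|\le C/|h_B(x)|, \tag{3.4}$$
with $C$ locally uniform on $B$.

Evaluation at $(x,c,c'',\lambda(x))$ defines a homomorphism
$$\mathcal A_B[1/\beta_B][g]\cong\mathcal A_B[1/\beta_B][\Lambda]/(Q)\longrightarrow\mathbb C.$$
By (3.2), the ring $\mathcal A_B[1/\beta_B,v_1,\dots,v_r,1/J,1/q]$ is an integral extension of the ring on the left. By lying over, the homomorphism extends to it. The images of $v_1,\dots,v_r$ form a vector $v$ with $f(v)=c$, $g(v)=\lambda(x)$ and $J(v)\ne0$. Each coordinate of $h_B(x)v$ is a root of a fixed monic polynomial with coefficients in $\mathcal O(B)$, evaluated at $x$. This proves (3.4).

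Let $T_0$ be the set of points of $U\setminus D_0$ at which some root is not realized, and let $T$ be its closure in $U$. Over $B$, clear denominators using functions without zeros off $D_0$. Membership of $x$ in $T_0$ is then expressed by polynomial equations and inequations, quantified over the root and over $v$. Their coefficients are values at $x$ of finitely many functions in $\mathcal O(B)$.

By Chevalley's theorem, $T_0\cap B$ is the preimage of a constructible set under a holomorphic map. It is therefore a finite union of differences of analytic sets, so its closure is analytic. Thus $T$ is analytic in $U$. It is proper because $T\cap B\subset\{h_B=0\}$.

**Step 5: estimates on $P$, and case (I).** For $a\in L_0$, let $\chi_a\in\mathbb F[\Lambda]$ be the characteristic polynomial of multiplication by $a$. Then
$$\chi_a^c(\Lambda)=\prod_\lambda(\Lambda-\iota_\lambda a).$$
Let $\mu_{\nu j}\in\mathbb K$ be the coefficient of $\Lambda^{m-j}$ in $\chi^c_{a_\nu}$, for $1\le j\le m$. Admissibility, (3.3) and (3.4) give
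$$|h_B^{jk_\nu}\mu_{\nu j}|\le C^{jk_\nu}$$
off a hypersurface, with $C$ locally uniform on $B$. By Riemann's extension theorem these products are holomorphic.

Lemma 2.1 now gives a nonzero $h\in\mathcal O(P)$ for which $|h^{jk_\nu}\mu_{\nu j}|\le C^{jk_\nu}$ locally on $P$. The roots of $\Lambda^m+\sum b_j\Lambda^{m-j}$ have modulus at most $2\max_j|b_j|^{1/j}$. Consequently
$$|h^{k_\nu}\,\iota_\lambda a_\nu|\le C^{k_\nu}\quad\text{on }P\setminus D_0, \tag{3.5}$$
with $C$ locally uniform on all of $P$.

Let $D$ be the union of $D_0$, the zero set of $h$, and the zero divisor of the nonzero function $\mu_{0m}=\pm\prod_\lambda\iota_\lambda a_0$. Off $D$, all $\iota_\lambda a_\nu$ are holomorphic and all $\iota_\lambda a_0$ are zero-free. In case (I), choose any root and put $\hat a_\nu=\iota_\lambda a_\nu$. Conclusions 1 and 2 follow from (3.5) and (3.3).

**Step 6: case (II).** Take $e=m!$. After pullback by $\rho$, the roots of $Q^c$ are single-valued off $\{\zeta=0\}$ and meromorphic on $V$. They give embeddings $\iota_1,\dots,\iota_m:L_0\to\mathcal M(V)$. Consider the $\mathbb Q$-vector spaces
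$$\mathcal V=\{a\in L_0:\operatorname{ord}a\ge0\},\qquad
\mathcal V_j=\{a\in\mathcal V:\iota_ja\text{ has no pole along }\zeta=0\}.$$

We claim that $\mathcal V=\bigcup_j\mathcal V_j$. If $a\in\mathcal V$ lies in no $\mathcal V_j$, then every $\iota_j(1/a)$ has positive order along $\zeta=0$. The non-leading coefficients of $\chi^c_{1/a}$ therefore have positive order along $\Gamma$. Specialization preserves orders, so the same holds for $\chi_{1/a}$. The equation $\chi_{1/a}(1/a)=0$ forces $\operatorname{ord}(1/a)>0$, a contradiction.

A vector space over an infinite field is not a finite union of proper subspaces. Hence $\mathcal V=\mathcal V_j$ for some $j$. Put $\hat a_\nu=\iota_ja_\nu$. Since $\mathcal V$ contains all $a_\nu$ and $1/a_0$, the functions $\hat a_\nu$ and $1/\hat a_0$ are holomorphic on $V$.

The function $h\circ\rho$ has no zeros off $\{\zeta=0\}$. Thus (3.5) and the maximum principle in $\zeta$ give conclusion 1 after shrinking $V$. Conclusion 2 follows from (3.3). ∎

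## 4. Proof of Theorem B

Let $\Omega\subset Y$ be a domain. Let $P\subset Y$ be an open set identified with a polydisc or with $\mathbb C^n$. Suppose that $U$ is a component of $\Omega\cap P$ and that $(U,P)$ is a Hartogs pair. Put $F=P\setminus U$.

### Continuing a spray

Near the zero section over $U$, a spray on $\Omega$ has an expansion
$$s(v)=x+\sum_{k\ge1}s_k(v),\qquad v\in E_x,$$
where $s_k$ is $\mathbb C^n$-valued and homogeneous of degree $k$. By Cauchy's estimates, the components of the $s_k$ form an admissible sequence.

Apply Proposition 3.1 to an admissible sequence containing these components, on $E|_U$ or on a direct sum having $E|_U$ as a summand. Define
$$\sigma(y,t)=\rho(y)+\sum_{k\ge1}\hat s_k(y)t^k.$$
After shrinking $V$, this is a holomorphic map $V\times\{|t|<\varepsilon\}\to P$.

If $\rho(y)\in U\setminus(D\cup T)$, conclusion 2 and the identity theorem give $\sigma(y,t)=s(tv)$ for some $v\in E_{\rho(y)}$. This disc lies in $\Omega\cap P$ and meets $U$, so it lies in $U$. Thus
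$$\sigma(y,t)\in F\ \Longrightarrow\ \rho(y)\in F\cup D\cup T. \tag{4.1}$$

In case (I), the maps $\sigma(\cdot,t)$ have local inverses $\tau_t$, defined on a fixed neighbourhood $V'$ of $p$ for small $t$. By (4.1), $\tau_t(F\cap V')\subset F\cup T$. Since $T$ is $1$-small,
$$\tau_t(F^{(1)}\cap V')\subset F^{(1)}. \tag{4.2}$$
Moreover, $\tau_0=\mathrm{id}$ and $\partial_t\tau_t(p)|_{t=0}=-\hat s_1(p)$.

**For the rest of this section, $\Omega$ is weakly subelliptic.**

Choose sprays $s^i:E^i\to\Omega$ for $1\le i\le n$, with repetitions allowed, such that
$$a_0(v_1,\dots,v_n)=\det\big(s^1_1(v_1),\dots,s^n_1(v_n)\big) \tag{4.3}$$
is not identically zero on $\bigoplus_i E^i|_U$.

**Lemma 4.1.** *The set $F$ is $1$-small. In particular, $U$ is dense in $P$.*

*Proof.* Apply Proposition 3.1 to (4.3) and the components of all $s^i_k$. We show that $F^{(1)}$ contains a neighbourhood of each $p\in F^{(1)}\setminus D$. This is clear if $p\notin\overline U$.

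If $p\in\overline U$, conclusion 2 and the identity theorem give $\hat a_0=\det(\hat s^1_1,\dots,\hat s^n_1)$. Hence
$$(t_1,\dots,t_n)\longmapsto\tau^1_{t_1}\circ\dots\circ\tau^n_{t_n}(p) \tag{4.4}$$
is locally biholomorphic at $0$. By (4.2), it takes values in $F^{(1)}$.

Thus $F^{(1)}\setminus D$ is open and closed in the connected set $P\setminus D$. It misses $U$, so it is empty. Now (S1) gives $F^{(1)}=\emptyset$. ∎

### Raising the codimension

**Lemma 4.2.** *Let $(u_1,u')$ be coordinates centred at $p$, and put $\Sigma=\{u_1=0\}$ and $\rho(\zeta,y')=(\zeta^e,y')$, with $e\geq1$. Let $\sigma(\zeta,y',t)$ be a holomorphic germ at $0$ such that $\sigma(\cdot,0)=\rho$ and $\partial_t\sigma(0)$ is transverse to $\Sigma$. Suppose there is a $k$-small set $S$ such that*
$$\sigma(\zeta,y',t)\in F,\ \ \zeta\ne0\quad\Longrightarrow\quad\rho(\zeta,y')\in S.$$
*Then $F\cap\Sigma$ is $(k+1)$-small near $p$.*

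*Proof.* The derivative of $\sigma$ with respect to $(y',t)$ is invertible at $0$. We can therefore solve $\sigma(\zeta,y',t)=(0,u')$ for $y'$ and $t$ as holomorphic functions of $(\zeta,u')$. The solution satisfies $y'(0,u')=u'$.

Hence $(\zeta,u')\mapsto(\zeta,y'(\zeta,u'))$ is locally biholomorphic. Near $0$ it maps $\{\zeta\ne0\}\times(F\cap\Sigma)$ into the $k$-small set $\rho^{-1}(S)\setminus\{\zeta=0\}$. By (S4), $F\cap\Sigma$ is $k$-small in $\Sigma$ near $p$. ∎

**Lemma 4.3.** *The set $F$ is $2$-small. Moreover, there is an analytic set $A\subset P$ of codimension at least $2$ such that $F\setminus A$ is $3$-small.*

*Proof.* We prove the following for $k=1,2$: if $F$ is $k$-small, then $F$ is $(k+1)$-small outside an analytic set of codimension at least $2$. By Lemma 4.1, the case $k=1$ gives the first assertion. The case $k=2$ then gives the second.

Whenever we apply Proposition 3.1, we may assume that $T$ is $k$-small. This is automatic for $k=1$. For $k=2$, the hypersurface part of $T$ extends to $P$ by (S2), and we move it from $T$ to $D$.

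First apply the proposition as in Lemma 4.1. Let $\Sigma$ be any locally closed smooth hypersurface, and let $p\in\Sigma\setminus D$. The vectors $\hat s^i_1(p)$ form a basis, so one of them is transverse to $\Sigma$. By (4.1), Lemma 4.2 applies with $e=1$ and $S=F\cup T$. Thus $(F\cap\Sigma)\setminus D$ is $(k+1)$-small. Countably many such $\Sigma$ cover $F$, so $F\setminus D$ is $(k+1)$-small.

Now let $\Gamma$ be an irreducible component of $D$, with reduced equation $\gamma$. It has a regular point in $U$. By domination at that point, some spray $s$ satisfies
$$a_0:=d\gamma(s_1)\not\equiv0\quad\text{over }\Gamma\cap U.$$
Apply Proposition 3.1 to $\Gamma$, this $a_0$, and the Taylor coefficients of $s$. We obtain sets $D_\Gamma$ and $T_\Gamma$, with $T_\Gamma$ $k$-small.

At $p\in\Gamma\setminus\operatorname{Sing}D_\Gamma$ we are in case (II). Since $U$ is dense, $d\gamma_p(\hat s_1(0))=\hat a_0(0)\ne0$. By (4.1) and Lemma 4.2, $F\cap\Gamma$ is $(k+1)$-small near $p$.

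The locally finite union $A=\bigcup_\Gamma(\Gamma\cap\operatorname{Sing}D_\Gamma)$ is analytic of codimension at least $2$, and $F\setminus A$ is $(k+1)$-small. ∎

### Analyticity

We use the following case of Siu's Hartogs theorem for coherent sheaves [Si71]; see also [Si74].

> *Let $G\subset\mathbb C^{n-2}$ be a polydisc and $G'\subset G$ a nonempty open set. Every reflexive coherent sheaf on $\big(G\times(\Delta^2\setminus\{0\})\big)\cup(G'\times\Delta^2)$ extends to a reflexive coherent sheaf on $G\times\Delta^2$.*

Siu's hypothesis is the gap-sheaf condition $\mathcal F^{[n-2]}=\mathcal F$, which reflexive sheaves satisfy. Taking the double dual makes the extension reflexive.

**Lemma 4.4.** *The set $F^{(3)}$ is analytic in $P$ of pure codimension $2$, or empty. The set $F\setminus F^{(3)}$ is analytic in $P\setminus F^{(3)}$ of codimension at least $3$.*

*Proof.* For $n=2$, Lemma 4.3 says that $F$ is discrete, and we are done. Let $n\ge3$. Take $A$ from Lemma 4.3. Let $A'$ be the union of its irreducible components of codimension $2$ that lie in $F$.

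*Extension of the bundles.* Let $j:U\to P$ be the inclusion. For a vector bundle $E$ on $U$, put $\mathcal E=j_*\mathcal O(E)$. Let $W\supset U$ be the largest open set on which $\mathcal E$ is coherent and reflexive.

A reflexive coherent sheaf is locally the kernel of a map between free sheaves, so its sections extend across $F$ by (S2). Any local reflexive extension of $\mathcal O(E)$ therefore coincides with $\mathcal E$. We deduce two statements.

(a) Let $M$ be a connected locally closed submanifold of codimension $2$, with a neighbourhood $N$ such that $N\setminus M\subset W$. If $M$ meets $W$, then $M\subset W$. Indeed, $M\cap W$ is open in $M$, and Siu's theorem shows that it is closed.

(b) If $N$ is open and $N\setminus W$ is $3$-small, then $N\subset W$. Otherwise, by (S3), near one of its points $N\setminus W$ lies in a submanifold of codimension at least $3$. That submanifold lies locally in one of codimension $2$, and (a) gives a contradiction.

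By (b), $P\setminus A\subset W$. If $A''\not\subset F$ is a component of $A$ of codimension $2$, then $A''\setminus\operatorname{Sing}A$ is connected and meets $U$. It lies in $W$ by (a). The rest of $A\setminus A'$ is $3$-small, so (b) gives $P\setminus A'\subset W$.

*Identification of $F$.* For every spray, $s_1$ extends to a morphism $\mathcal E\to\mathcal O^n$ of coherent sheaves on $P\setminus A'$. Let $Z\subset P\setminus A'$ be the set where the images of all these morphisms fail to generate $\mathcal O^n$. It is the intersection, over finite families of sprays, of supports of coherent cokernels. Hence it is analytic. Weak subellipticity gives $Z\subset F$.

Suppose $p\in F\setminus(A'\cup Z)$. There are a polydisc $N\ni p$, sprays $s^1,\dots,s^n$, and sections $\xi_i$ of their bundles over $N\setminus F$, such that the extensions of $s^i_1(\xi_i)$ form a basis at $p$. All the maps $s^i_k(\xi_i)$ extend holomorphically to $N$. Lemma 2.1, applied to $(N\setminus F,N)$, bounds them by $C^k$ near $p$. Thus
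$$\sigma^i(x,t)=x+\sum_{k\geq1} s^i_k(\xi_i)(x)\,t^k$$
is holomorphic near $(p,0)$.

For $x\notin F$ this equals $s^i(t\xi_i(x))$ and lies in $U$. The local inverses $\tau^i_t$ therefore map $F$ into $F$. The map (4.4) now shows that $F$ contains a neighbourhood of $p$, which is impossible. Hence $F\setminus A'=Z$.

Finally, suppose $Z$ has a component of codimension $2$. Since $F\setminus A$ is $3$-small, $Z$ then contains a nonempty open part of a codimension-two component $A''\not\subset A'$ of $A$. The set $A''\setminus A'$ is irreducible, so it lies in $Z$. Thus $A''\subset F$, contradicting the definition of $A'$. Therefore $\operatorname{codim}Z\ge3$ and $F^{(3)}=A'$. ∎

*Proof of Theorem B.* Put
$$\Omega_1=Y\setminus(Y\setminus\Omega)^{(2)},\qquad A_2=\Omega_1\cap(Y\setminus\Omega)^{(3)},\qquad A_3=\Omega_1\setminus(\Omega\cup A_2).$$
The domain $\Omega$ is dense in the open set $\Omega_1$, so $\Omega_1$ is connected. By (S2), $(\Omega\cap P,P)$ is a Hartogs pair for every coordinate polydisc $P\subset\Omega_1$. Lemma 4.4 gives the assertions about $A_2$ and $A_3$.

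Let $B\subset Y$ be a coordinate ball, and suppose $\phi(\overline H)\subset\Omega_1\cap B$ in its coordinates. Then $P=\phi(\Delta^n)$ lies in $B$. By (S2), $\Omega\cap\phi(H)$ is connected, and its holomorphic functions extend to $\phi(H)$, hence to $P$.

Let $U$ be the component of $\Omega\cap P$ containing $\Omega\cap\phi(H)$. Then $(U,P)$ is a Hartogs pair, and Lemma 4.3 gives $P\subset\Omega_1$. Thus $\Omega_1\cap B$ is pseudoconvex, so $\Omega_1$ is locally Stein. ∎

## 5. Proofs of Theorem A and Corollary C

If $Y$ is Stein, then $\Omega_1$ is Stein by the Docquier–Grauert theorem [DG].

*Proof of Theorem A(a).* Apply Theorem B to $Y\setminus K$. The Stein domain $\Omega_1$ has compact complement, so Hartogs' extension theorem gives $\Omega_1=Y$. Then $A_2$ is a compact analytic subset of a Stein manifold, hence finite.

If $n=2$, then $A_3$ is empty. If $n\ge3$, then $A_2$ is empty because it has pure positive dimension. In that case $K=A_3$ is compact and analytic in $Y$, hence finite.

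Conversely, the complement in $\mathbb C^n$ of an algebraic set of codimension at least $2$ is elliptic [G]. This applies to finite sets. ∎

*Proof of Theorem A(b).* Use the Hartogs pair $(\mathbb C^n\setminus K,\mathbb C^n)$. If a spray is not constant on fibres, some component of some $s_k$ is not identically zero. Enumerate the components with this one as $a_0$, and apply Proposition 3.1. Write $D=\{\eta=0\}$ with $\eta$ entire.

Since $K$ is not $1$-small, (S1) gives $K^{(1)}\not\subset D$. Hence $\log|\eta|+|z|^2$ attains its maximum over $K^{(1)}$ at a point $p\notin D$. By (4.2), which required no domination, the holomorphic disc $t\mapsto\tau_t(p)$ lies in $K^{(1)}$.

This disc is nonconstant, since otherwise $\sigma(p,t)\equiv p$, contrary to $\hat a_0(p)\ne0$. A strictly plurisubharmonic function cannot have a local maximum along a nonconstant holomorphic disc. This is a contradiction. ∎

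*Proof of Corollary C.* Put $F=A_2\cup A_3\subset\Omega_1$. We first construct a plurisubharmonic function on $\Omega_1$ that equals $-\infty$ on $F$ and is finite and continuous on $\Omega$.

Fix $x\in\Omega$. Choose $f\in\mathcal O(\Omega_1)$ vanishing on $A_2$, with $f(x)\ne0$. On the Stein manifold $\{f\ne0\}$, choose a holomorphic function $g$ vanishing on $A_3\cap\{f\neq0\}$, with $g(x)\ne0$. Extend $g$ from the closed submanifold $\{wf=1\}$ of $\Omega_1\times\mathbb C$, and expand in $w$. This gives $g=\sum_{j\ge0}g_jf^{-j}$ with $g_j\in\mathcal O(\Omega_1)$. For every compact $L\subset\Omega_1$ and $\delta>0$, we have $|g_j|\le C_{L,\delta}(\delta/2)^j$ on $L$.

Put $G_N=\sum_{j<N}g_jf^{N-j}\in\mathcal O(\Omega_1)$. Then
$$|G_N|\le2C_{L,\delta}\,\delta^N\quad\text{on }L\cap\big(\{|f|\le\delta\}\cup F\big).$$
Where $|f|\le\delta$, this follows from the definition. At points of $F$ with $|f|>\delta$, it follows from $G_N=-\sum_{j\ge N}g_jf^{N-j}$.

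Taking $\delta$ large shows that the functions $N^{-1}\log|G_N|$ are uniformly bounded above on $L$. Taking $\delta$ small shows that they tend uniformly to $-\infty$ on $F\cap L$. Near $x$ they converge uniformly to $\log|f|$, because $G_N/f^N\to g$.

Choose compact exhaustions $(L_k)$ of $\Omega_1$ and $(L'_k)$ of $\Omega$ with $L_k'\subset L_k$. Fix $k$, and take the maximum of the preceding functions over finitely many suitable points $x\in L_k'$. We obtain plurisubharmonic functions $w_N$ and a constant $C>0$ such that, for large $N$, $w_N\le C$ on $L_k$ and $w_N\ge-C$ on $L_k'$. Moreover, $w_N\to-\infty$ uniformly on $F\cap L_k$.

For large $N$, the continuous plurisubharmonic function $u_k=\max\{-1,w_N/(2^kC)\}$ therefore satisfies
$$u_k\le2^{-k}\text{ on }L_k,\qquad |u_k|\le2^{-k}\text{ on }L_k',\qquad u_k=-1\text{ on }F\cap L_k.$$
The sum $\sum_ku_k$ is the required function.

Add a smooth strictly plurisubharmonic function on $\Omega_1$, and apply Richberg's approximation theorem [R] on $\Omega$ with error at most $1$. We obtain a smooth plurisubharmonic function $u$ on $\Omega$ that tends to $-\infty$ at every point of $F$.

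Let $\theta$ be a smooth convex increasing function with $\theta(t)=-\log(-t)$ for $t\le-1$. Let $\omega_1$ be a complete Kähler form on the Stein manifold $\Omega_1$. Then
$$\omega=\omega_1+i\partial\bar\partial(\theta\circ u)$$
is a Kähler form on $\Omega$. It dominates $\omega_1$, and on $\{u<-1\}$ it dominates $u^{-2}\,i\partial u\wedge\bar\partial u$. A path of finite $\omega$-length therefore converges in $\Omega_1$, and $u$ is bounded below along it. Its limit lies in $\Omega$, so $\omega$ is complete. ∎

## 6. Proof of Theorem D

We begin with an explicit instance of Serre's construction of rank-two bundles.

**Lemma 6.1.** *Let $S\subset\mathbb C^2\setminus\{0\}$ be the set of terms of a sequence tending to $0$. There is a holomorphic vector bundle of rank $2$ on $\mathbb C^2\setminus\{0\}$ with a holomorphic section whose zero set is $S$.*

*Proof.* Choose linear coordinates that are both injective and zero-free on $S$. Write $S=\{(\alpha_j,\beta_j)\}$. The sets $\{\alpha_j\}$ and $\{\beta_j\}$ are closed and discrete in $\mathbb C^*$. Choose $\varphi,\psi,\kappa\in\mathcal O(\mathbb C^*)$ with
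$$\varphi^{-1}(0)=\{\alpha_j\},\qquad\psi(\alpha_j)=\beta_j,\qquad\kappa(\beta_j)=1/\alpha_j.$$
The open sets
$$V_1=\{z_1\ne0\},\qquad V_2=\{z_2\ne0,\ z_1\kappa(z_2)\ne1\}$$
cover $\mathbb C^2\setminus\{0\}$, and $V_2$ misses $S$. On $V_1$, the functions $\xi_1=\varphi(z_1)$ and $\xi_2=z_2-\psi(z_1)$ have common zero set $S$.

Since $V_1\cap V_2$ is Stein, there are holomorphic functions $a,b$ on it with $a\xi_1+b\xi_2=1$. Glue the trivial rank-two bundles by the matrix
$$\begin{pmatrix}\xi_1&-b\\ \xi_2&a\end{pmatrix}.$$
The sections $(1,0)^t$ on $V_2$ and $(\xi_1,\xi_2)^t$ on $V_1$ glue to the required section. ∎

### Subellipticity

Write points of $(\mathbb C^2\setminus\{0\})\times\mathbb C$ as $x=(z,w)$, and write $p_j=(q_j,w_j)$. For a complex $2\times2$ matrix $M$, put
$$\phi^M_t(z,w)=(e^{tM}z,\ w+t),\qquad\pi_M(z,w)=e^{-wM}z.$$
The flow $\phi^M_t$ preserves $(\mathbb C^2\setminus\{0\})\times\mathbb C$ and each fibre of $\pi_M$.

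The points $\pi_M(p_j)$ are nonzero and tend to $0$. Let $S_M$ be the set of these points. Lemma 6.1 gives a bundle $G_M$ with a section $\xi_M$ vanishing exactly on $S_M$. On the bundle $(\pi_M^*G_M^*)|_X$, define
$$s^M(x,\ell)=\phi^M_{\ell(\xi_M(\pi_M(x)))}(x).$$
If $\pi_M(x)\in S_M$, this equals $x$. Otherwise the whole orbit of $x$ avoids the points $p_j$. Thus $s^M$ is a spray on $X$. When $\pi_M(x)\notin S_M$, its fibre derivative at $0_x$ has image $\mathbb C\cdot(Mz,1)$.

Call a triple of matrices $(M_1,M_2,M_3)$ *good at* $x$ if $\pi_{M_i}(x)\notin S_{M_i}$ for all $i$ and the three vectors $(M_iz,1)$ are independent. The three corresponding sprays then dominate at $x$. For a fixed triple, the points where it is not good form an analytic subset of $X$.

For fixed $x\in X$, the triples that are not good at $x$ lie in a countable union of proper analytic subsets of $\mathbb C^{12}$. Indeed, independence holds generically because $z\ne0$. Also, $\pi_M(x)=\pi_M(p_j)$ means
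$$e^{(w_j-w)M}z=q_j.$$
If $w=w_j$, this never holds, since $x\ne p_j$. If $w\ne w_j$, the left side is a nonconstant function of $M$. By Baire's theorem, some triple is therefore good at all points of any given countable subset of $X$.

Start with $Z_0=X$. Given an analytic set $Z_k\subset X$, choose a point in each of its countably many irreducible components, and a triple good at all these points. Let $Z_{k+1}\subset Z_k$ be the set where that triple is not good. The dimension drops at each step, so $Z_4=\emptyset$.

Hence at most twelve sprays dominate everywhere on $X$. Pulling them back and adding the translation spray of $\mathbb C^{n-3}$ shows that $U=X\times\mathbb C^{n-3}$ is subelliptic.

### No single spray dominates

The set $F=\mathbb C^n\setminus U$ is closed and $2$-small, so $(U,\mathbb C^n)$ is a Hartogs pair.

The set $F$ lies in no hypersurface of $\mathbb C^n$. To see this, fix the last $n-3$ coordinates. It suffices to show that a nonzero entire function $\eta$ on $\mathbb C^3$ cannot vanish at all $p_j$. Near $0$, write
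$$\eta=w^c\Big(z_2^b\big(z_1^a\,\eta_0(z_1)+O(z_2)\big)+O(w)\Big),\qquad\eta_0(0)\ne0.$$
Since $e^{-j}=o(j^{-a})$ and $e^{-j^2}=o(j^{-a}e^{-bj})$, we have $\eta(p_j)\ne0$ for large $j$.

Non-ellipticity could now be deduced from [K26]. We use Proposition 3.1 to obtain the stronger assertion of Theorem D.

Suppose a spray $s:E\to U$ dominates at some point. For $v_1,\dots,v_n\in E_x$, expand
$$s(t_1v_1+\dots+t_nv_n)=x+\sum_{|\alpha|\ge1}b_\alpha(v_1,\dots,v_n)\,t^\alpha.$$
The function $a_0=\det(s_1(v_1),\dots,s_1(v_n))$ is not identically zero. By Cauchy's estimates, $a_0$ and the components of the $b_\alpha$ form an admissible sequence on $E^{\oplus n}$.

Apply Proposition 3.1 and choose $p\in F\setminus D$. The series
$$\sigma(x,t)=x+\sum_{|\alpha|\ge1}\hat b_\alpha(x)\,t^\alpha$$
converges near $(p,0)\in\mathbb C^n\times\mathbb C^n$. Since $U$ is dense, conclusion 2 gives $\det\partial_t\sigma(p,0)=\hat a_0(p)\ne0$. By the implicit function theorem, for every $x$ near $p$ there is a small $t$ with $\sigma(x,t)=p$.

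Choose such an $x$ in $U\setminus(D\cup T)$. Conclusion 2 gives $v_1,\dots,v_n\in E_x$ with
$$p=\sigma(x,t)=s(t_1v_1+\dots+t_nv_n)\in U.$$
This contradicts $p\in F$ and proves Theorem D. ∎
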